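\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\X{{\mathbf X}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Bohmian trajectories with finite energy]{Bohmian trajectories and Lagrangian flows for quantum fluids with finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bohmian trajectories exist globally and form a unique flow for every wave function of finite energy, in any dimension and without any smoothness of the potential. For atoms and molecules this holds for all initial states in $H^{1/2}$, and below this exponent even the free current may fail to be locally integrable. Both results follow from a uniqueness theorem for flows which requires no derivative of the velocity and allows vacuum. The same theorem provides particle paths for the finite energy weak solutions of the Maxwell-Schr\"odinger system.
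\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}
This paper is concerned with the ordinary differential equation
\begin{equation}\label{eq:ode}
\dot X_t=v(t,X_t),\qquad v=\frac{J}{\rho},
\end{equation}
where $\rho=|\psi|^2$ and $J=\IM\langle\psi,(\nabla-iA)\psi\rangle$ are the density and the current of a solution $\psi(t):\R^d\to\C^n$ to
\begin{equation}\label{eq:schr}
i\d_t\psi=-\frac12(\nabla-iA)^2\psi+V\psi,\qquad\psi(0)=\psi_0.
\end{equation}
Here $A$ is a real vector potential, $V$ takes values in the Hermitian matrices and $\langle\cdot,\cdot\rangle$ is the scalar product of $\C^n$, antilinear in the first entry. For $N$ particles we have $d=3N$, and the masses are absorbed in the coordinates.

Equation \eqref{eq:ode} is the law of motion of Bohmian mechanics \cite{Bo}. That theory reproduces the quantum statistics provided the solutions to \eqref{eq:ode} exist for all times and carry $\rho(0)$ to $\rho(t)$, and it is deterministic provided they are unique. In quantum hydrodynamics the same equation defines the paths of the fluid particles.

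Global existence was proved by Berndl, D\"urr, Goldstein, Peruzzi and Zangh\`i \cite{BDGPZ}. They assume that the potential is smooth outside a small singular set and that $\psi_0$ lies in the domain of every power of the Hamiltonian. Teufel and Tumulka \cite{TT} gave a simpler and more general proof, for currents of class $C^1$. In both works $v$ is locally Lipschitz away from the nodes of $\psi$ and the singularities of $V$, and the task is to show that these sets are not reached.

The natural class of states is much larger, namely those of finite energy. In this class Carlen \cite{Ca} constructed the diffusions of Nelson's stochastic mechanics, and Markowich, Paul and Sparber \cite{MPS} studied Bohmian measures, whose definition does not involve trajectories. Hall \cite{Ha} pointed out that the usual derivation of the trajectory picture fails for some states of finite energy. To our knowledge it has remained open whether \eqref{eq:ode} defines a deterministic motion for all such states. The theory of DiPerna and Lions \cite{DL} and its extensions \cite{Am,BB,BC} do not answer this question. They require $\nabla v$ to be an integrable function, a measure, or a singular integral of an integrable function, while the energy only gives $v\in L^2(\rho\,dx)$.

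We approach the problem through the polar factorization of Antonelli and Marcati \cite{AM}, in the magnetic form given by Antonelli, D'Amico and Marcati \cite{ADM}. It replaces $\psi$ by $\sqrt\rho$ and $\Lambda=J/\sqrt\rho$, which remain under control in the vacuum. As observed in \cite{ADM}, the energy bounds $\nabla\sqrt\rho$ and $\Lambda$ in $L^2$ and the curl $\nabla\wedge J$ in $L^1$. There these bounds are found to be too weak to handle the Lorentz force. We show that they are enough to determine the trajectories.

Let $\rho(t)\geq0$, $t\in[0,T]$, be a narrowly continuous family of densities with constant finite mass. Let $J=\sqrt\rho\Lambda$, where $\Lambda=0$ on the vacuum $\{\rho=0\}$. Our hypotheses are
\begin{itemize}
\item[(H1)] $\nabla\sqrt\rho,\ \Lambda\in L^2_{loc}([0,T]\times\R^d)$;
\item[(H2)] $\nabla\wedge J:=(\d_jJ_k-\d_kJ_j)_{j,k}$ belongs to $L^1_{loc}([0,T]\times\R^d)$ and vanishes a.e. on the vacuum;
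\item[(H3)] $\d_t\rho+\diver J=0$ and $J/(1+|x|)\in L^1([0,T]\times\R^d)$.
\end{itemize}
We fix Borel representatives and set $v=0$ on the vacuum. An \emph{integral curve} is an absolutely continuous curve which satisfies \eqref{eq:ode} for a.e. $t$. We write $\rho_0=\rho(0)$, $\mathcal C=C([0,T];\R^d)$ and $e_t(X)=X_t$.

\begin{definition}\label{def:flow}
A flow for $(\rho,J)$ is a Borel map $\X:\R^d\to\mathcal C$ such that $\X(x)$ is an integral curve starting at $x$ for $\rho_0$-a.e. $x$, and $(\X_t)_\#\rho_0=\rho(t)$ for all $t\in[0,T]$.
\end{definition}

The last property is called equivariance in Bohmian mechanics. It makes the definition independent of the representative of $v$.

\begin{thm}[Lagrangian flow]\label{th:1}
Under (H1)--(H3) there exists a flow $\X$, and it is unique up to $\rho_0$-null sets. Moreover
\begin{itemize}
\item outside a $\rho_0$-null set, trajectories with different starting points never meet;
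\item if $\eta$ is a finite measure on $\mathcal C$, concentrated on integral curves, and $(e_t)_\#\eta\leq C\rho(t)$ for all $t$, then $X=\X(X_0)$ for $\eta$-a.e. $X$.
\end{itemize}
\end{thm}

Our second result answers the question above. Let $D\subset\R^d$ be any open set and let $V=V_+-V_-$, with $V_\pm\geq0$. We assume that $V_+\in L^1_{loc}(D)$ and that $V_-$ is form bounded with respect to $-\frac12\Delta$ on $H^1_0(D)$, with relative bound less than one. Then $H=-\frac12\Delta+V$ is defined as a form sum on
\begin{equation*}
\mathcal Q=\{u\in H^1_0(D;\C^n)\;:\;V_+^{1/2}u\in L^2\}.
\end{equation*}
Functions in $\mathcal Q$ are extended by zero to $\R^d$.

\begin{thm}[Finite energy states]\label{th:2}
For every $\psi_0\in\mathcal Q$ the density and the current of $e^{-itH}\psi_0$ have a unique flow, defined for all times. If $\psi_0^k\to\psi_0$ in $\mathcal Q$, then the corresponding flows converge in $\rho_0$-measure, uniformly on bounded time intervals.
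\end{thm}

For atoms and molecules we can go below the energy space. Let $d\geq3$, let $S_1,\dots,S_M\subset\R^d$ be affine subspaces of codimension three, and assume
\begin{equation}\label{eq:coul}
|V(x)|\leq CU(x),\qquad U(x):=1+\sum_{\alpha=1}^M\frac1{\dist(x,S_\alpha)}.
\end{equation}

\begin{thm}[Coulomb systems]\label{th:3}
Let $V$ satisfy \eqref{eq:coul}, let $\psi_0\in H^a(\R^d)$ and $\psi=e^{-itH}\psi_0$.
\begin{itemize}
\item[(i)] If $a\geq\frac12$, there is a unique flow, defined for all times, and $\rho_0$-a.e. trajectory never meets $\bigcup S_\alpha$.
\item[(ii)] If $a>\frac12$, then $\rho_0$-a.e. trajectory avoids the nodes. More precisely, as $\eps\to0$ the functions $t\mapsto(e^{\eps\Delta}\psi)(t,\X_t(x))$ converge locally uniformly to a continuous function without zeros.
\item[(iii)] If $0\leq a<\frac12$ and $V=0$, there exists $\psi_0\in H^a$ whose current is not locally integrable in space-time.
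\end{itemize}
\end{thm}

The proof of Theorem \ref{th:1} rests on the identity
\begin{equation*}
\Delta J=\diver(\nabla\wedge J)-\d_t\nabla\rho.
\end{equation*}
The part of $J$ on which we have no spatial information is thus a time derivative. We remove it by a change of variables, one length scale at a time. Every error is either quadratic in $(\nabla\sqrt\rho,\Lambda)$ or linear in $\nabla\wedge J$, hence integrable. It follows that two trajectories need an action of order $1/|\log r|$ to increase their distance from $r/2$ to $r$, and the sum of these costs over dyadic $r$ diverges.

Some of the ingredients come from earlier work. The change of variables is a normal form, generated by a variant of the osmotic velocity which transports a density along the heat flow, as in \cite{KM}. Logarithmic estimates for the distance of two trajectories go back to \cite{CDL}. Equi-integrability was used to absorb a full logarithm in \cite{BC}, and square functions were used to gain half a logarithm in \cite{BJ}. Existence is deduced from Ambrosio's superposition principle.

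\begin{rem}
The flows constructed in \cite{BDGPZ,TT} are equivariant, so they coincide with ours whenever both are defined. As in the DiPerna-Lions theory, our uniqueness statement concerns families of curves dominated by $\rho$, and not each single integral curve. Under (H1)--(H3) alone almost every trajectory spends zero time in the vacuum, but we do not claim that it never touches it.
\end{rem}

\begin{rem}
Some condition on the curl is needed. For the bounded divergence free field of Depauw \cite{De} the density $\rho\equiv1$ satisfies (H1), and yet bounded solutions to the continuity equation are not unique. Where $\rho$ is constant, (H2) says that the vorticity is integrable, which is the situation of \cite{BC}.
\end{rem}

Section \ref{sect:prel} contains the notation and the tools we need. In Section \ref{sect:uniq} we prove uniqueness of trajectories, and in Section \ref{sect:glob} we deduce Theorem \ref{th:1} and the stability of the flow. Section \ref{sect:appl} is devoted to Theorems \ref{th:2} and \ref{th:3} and to quantum fluids. Part (ii) of Theorem \ref{th:3} is proved in the Appendix.

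\section{Notation and Preliminaries}\label{sect:prel}
We write $a\lesssim b$ for $a\leq Cb$. In Section \ref{sect:uniq} the constants depend only on $d$ and on the number of derivatives taken. The space $L^p(\rho)$ refers to the measure $\rho\,dxdt$ on $[0,T]\times\R^d$. Convolutions act on $x$ only, $\zeta_s(y)=s^{-d}\zeta(y/s)$ for a kernel $\zeta$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. We use the Gaussian averages
\begin{equation*}
P_s=e^{s^2\Delta/2},\qquad\d_sP_s=s\Delta P_s,
\end{equation*}
and the three kernels
\begin{equation*}
\phi(y)=c_d\langle y\rangle^{-d-5},\qquad\kappa(y)=\langle y\rangle^{-d-3},\qquad\kappa'(y)=\langle y\rangle^{-d-1},
\end{equation*}
where $\int\phi=1$. If $\zeta$ has an integrable, radially decreasing majorant and $f\in L^p$, $1\leq p<\infty$, then $\zeta_s\ast f\to(\int\zeta)f$ a.e. as $s\to0$, and $\sup_s|\zeta_s\ast f|$ is bounded by a multiple of the Hardy-Littlewood maximal function of $f$, see \cite[Chapter III]{St}.

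We say that $\Gamma\geq0$ is \emph{slowly varying at scale $s$} if $\Gamma(y)\lesssim\Gamma(x)$ whenever $|x-y|\leq s$. If $f\geq0$ and $\zeta\in\{\phi,\kappa,\kappa'\}$, then $\zeta_s\ast f$ has this property, and it is comparable to $\zeta_{s'}\ast f$ for $s/2\leq s'\leq s$.

\begin{lemma}\label{lemma:slow}
Let $0\leq\rho\in L^1(\R^d)$, $\rho\not\equiv0$, and let $\Gamma$ be slowly varying at scale $s$. Then
\begin{equation*}
\int\frac{\Gamma}{\phi_s\ast\rho}\,\rho\,dx\lesssim\int\Gamma\,dx.
\end{equation*}
\end{lemma}
\begin{proof}
The quotient $\Gamma/(\phi_s\ast\rho)$ is slowly varying, so its value at $x$ is bounded by a multiple of its mean over $B(x,s)$. We conclude by Fubini's theorem, since $s^{-d}\int_{B(y,s)}\rho\lesssim\phi_s\ast\rho(y)$.
\end{proof}

\begin{lemma}\label{lemma:sup}
Let $f$ be absolutely continuous on an interval $I$ and let $0<s^2\leq|I|$. If $s^{-2}|f|+|\dot f|\leq s^{-1}a+b$ a.e. on $I$, then
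\begin{equation*}
\sup_I|f|\leq\|a\|_{L^2(I)}+\|b\|_{L^1(I)}.
\end{equation*}
\end{lemma}
\begin{proof}
If $t\in I'\subset I$ and $|I'|=s^2$, then $|f(t)|\leq\int_{I'}(s^{-2}|f|+|\dot f|)$. Now apply the Cauchy-Schwarz inequality.
\end{proof}

The next two results are quoted from \cite[Section 3]{AC} and from \cite{KY}, respectively.

\begin{lemma}[Superposition principle]\label{lemma:super}
Let $\mu_t$, $t\in[0,T]$, be a narrowly continuous family of finite positive measures on $\R^d$. Let $b$ be a Borel vector field such that $\d_t\mu+\diver(b\mu)=0$ and $\int_0^T\int|b|(1+|x|)^{-1}d\mu_tdt<\infty$. Then there is a positive measure $\eta$ on $\mathcal C$, concentrated on integral curves of $b$, with $(e_t)_\#\eta=\mu_t$ for all $t$.
\end{lemma}

\begin{lemma}[Smoothing estimates]\label{lemma:KY}
For $d\geq3$ we have
\begin{equation*}
\||x|^{-1}e^{it\Delta/2}f\|_{L^2(\R^{1+d})}+\|\langle x\rangle^{-1}(1-\Delta)^{1/4}e^{it\Delta/2}f\|_{L^2(\R^{1+d})}\lesssim\|f\|_{L^2(\R^d)}.
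\end{equation*}
\end{lemma}

Finally we state the polar factorization of \cite{AM,ADM} in the form we need.

\begin{lemma}[Polar factorization]\label{lemma:polar}
Let $\psi\in L^2(0,T;H^1_{loc}(\R^d;\C^n))$ and $A\in L^2_{loc}([0,T]\times\R^d)$. Assume that $B=\nabla\wedge A$ and $\rho(|A|^2+|B|)$ are locally integrable. Set $D_j=\d_j-iA_j$, and let $\varphi=\psi/|\psi|$ outside the vacuum and $\varphi=0$ on it. Then $J=\sqrt\rho\Lambda$ and
\begin{equation}\label{eq:polar}
\begin{gathered}
\d_j\sqrt\rho=\RE\langle\varphi,D_j\psi\rangle,\qquad\Lambda_j=\IM\langle\varphi,D_j\psi\rangle,\\
\d_jJ_k-\d_kJ_j=2\IM\langle D_j\psi,D_k\psi\rangle-\rho B_{jk}.
\end{gathered}
\end{equation}
In particular (H1) and (H2) hold.
\end{lemma}
\begin{proof}
The first identity follows by differentiating $(|\psi|^2+\eps^2)^{1/2}$ and letting $\eps\to0$. The second one defines $\Lambda$. When $A=0$ the third one is clear for smooth $\psi$, and it is stable under convergence in $L^2_tH^1_{loc}$. For general $A$ we need in addition
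\begin{equation*}
\d_j(\rho A_k)-\d_k(\rho A_j)=A_k\d_j\rho-A_j\d_k\rho+\rho B_{jk}.
\end{equation*}
With $\rho$ replaced by $\min(\rho,L)\in L^\infty\cap L^2_tH^1_{loc}$, this follows by mollifying that factor. We then let $L\to\infty$ by dominated convergence, since $|A||\nabla\rho|\leq2|A\psi||\nabla\psi|$. Lastly, $\nabla\psi=0$ a.e. on $\{\psi=0\}$ by \cite[Theorem 6.19]{LL}, so $\nabla\wedge J$ vanishes a.e. on the vacuum.
\end{proof}

\section{Uniqueness of trajectories}\label{sect:uniq}
In this Section we work with a localized form of (H1)--(H3). We assume that $\rho$ is narrowly continuous, that $J=\sqrt\rho\Lambda$, and that
\begin{equation}\label{eq:hyp}
\begin{gathered}
\sqrt\rho\in L^2(0,T;H^1(\R^d)),\qquad\Lambda\in L^2([0,T]\times\R^d),\\
Q:=\d_t\rho+\diver J\in L^1([0,T]\times\R^d),\qquad\Omega:=\nabla\wedge J\in L^1([0,T]\times\R^d).
\end{gathered}
\end{equation}
We also assume that $\Lambda,Q,\Omega$ vanish a.e. on the vacuum, and that $\rho(t)\geq\chi_\ast^2$ for a fixed nonzero $\chi_\ast\in C^\infty_c(\R^d)$. Our aim is the following result.

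\begin{proposition}\label{prop:uniq}
There is a Borel function $G:[0,T]\times\R^d\to[0,\infty]$, $G\in L^1(\rho)$, with the following property. If $X,Y$ are integral curves such that
\begin{equation*}
\int_0^T\big(G(t,X_t)+G(t,Y_t)\big)\,dt<\infty
\end{equation*}
and $X_{t_0}=Y_{t_0}$ for some $t_0$, then $X=Y$.
\end{proposition}

For $0<s\leq1$ we define the regularized density and velocities
\begin{equation*}
m_s=\phi_s\ast\rho,\qquad v_s=\frac{P_sJ}{m_s},\qquad w_s=-\frac{s\nabla P_s\rho}{m_s}.
\end{equation*}
The function $m_s$ is locally bounded from below, because $\rho\geq\chi_\ast^2$. Since $\d_t\rho=Q-\diver J$, both $m_s$ and $w_s$ are of class $W^{1,1}$ in time with values in $C^k$ of any compact set of points $(s,x)$, for every $k$. This justifies the chain rule along absolutely continuous curves. The size of these fields is measured by
\begin{equation*}
\gamma_s=\frac{\kappa_s\ast\mathcal E}{m_s},\qquad\beta_s^2=\frac{\kappa_s\ast b_s}{m_s},
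\end{equation*}
where
\begin{equation*}
\mathcal E=|\nabla\sqrt\rho|^2+|\Lambda|^2+|Q|+|\Omega|,\qquad b_s=|s\nabla P_{s/\sqrt2}\nabla\sqrt\rho|^2+|s\nabla P_{s/\sqrt2}\Lambda|^2.
\end{equation*}
Both $\gamma_s$ and $\beta_s$ are slowly varying at scale $s$.

\begin{lemma}\label{lemma:fields}
Let $K_s=\d_sv_s-\d_tw_s$. For a.e. $t$, for all $x$, $s$ and all $k\geq0$ we have
\begin{equation}\label{eq:rough}
s^k|\nabla^kv_s|\lesssim\gamma_s^{1/2},\qquad s^k|\nabla^kw_s|\lesssim\min(1,s\gamma_s^{1/2}),\qquad s^k|\nabla^kK_s|\lesssim\gamma_s,
\end{equation}
and
\begin{equation}\label{eq:fine}
|\nabla w_s|+s^2|\d_t\nabla w_s|\lesssim\beta_s+s\gamma_s.
\end{equation}
\end{lemma}
\begin{proof}
We drop the index $s$ from $m,\gamma,\beta$, and we write $f=\cO(\Gamma)$ if $s^k|\nabla^kf|\lesssim\Gamma$ for every $k\geq0$. Such bounds can be multiplied. From $|\nabla^k\phi|\lesssim\phi$ we get $m=\cO(m)$ and $1/m=\cO(1/m)$. Also $P_s\rho=\cO(m)$.

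Let $\zeta$ be a kernel which is bounded, together with each of its derivatives, by a multiple of $\langle y\rangle^{-d-4}$. This weight is a multiple of $(\phi\kappa)^{1/2}$. Since $J=\sqrt\rho\Lambda$ and $\nabla\rho=2\sqrt\rho\nabla\sqrt\rho$, the Cauchy-Schwarz inequality gives the first of the bounds
\begin{equation*}
\zeta_s\ast J,\ \zeta_s\ast\nabla\rho=\cO(m\gamma^{1/2}),\qquad\zeta_s\ast Q,\ \zeta_s\ast\Omega=\cO(m\gamma),
\end{equation*}
while the second is immediate. The estimates for $v_s$ and $w_s$ follow. Moreover
\begin{equation*}
\d_sm=-\sum_j(y_j\phi)_s\ast\d_j\rho,\qquad\d_tm=\phi_s\ast Q-\diver(\phi_s\ast J),
\end{equation*}
so that
\begin{equation}\label{eq:m}
\nabla m,\ \d_sm=\cO(m\gamma^{1/2}),\qquad\d_tm=\cO(m\gamma)+\cO(s^{-1}m\gamma^{1/2}).
\end{equation}
With $(\diver\Omega)_k=\sum_j\d_j\Omega_{jk}$ we have $\Delta J=\diver\Omega+\nabla Q-\d_t\nabla\rho$. Hence the terms containing $\d_t\nabla P_s\rho$ cancel in $K_s$, and
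\begin{equation*}
mK_s=s\diver P_s\Omega+s\nabla P_sQ-v_s\,\d_sm+w_s\,\d_tm.
\end{equation*}
Each term on the right is $\cO(m\gamma)$. In the last one we use $w_s=\cO(1)$ for the first part of $\d_tm$ and $w_s=\cO(s\gamma^{1/2})$ for the second. This proves \eqref{eq:rough}.

By \eqref{eq:rough}, \eqref{eq:m} and the identity $\d_tw_s=\d_sv_s-K_s$ we have
\begin{equation*}
\nabla w_s=-\frac{s\nabla P_s\nabla\rho}{m}+\cO(s\gamma),\qquad s^2\d_t\nabla w_s=\frac{s^3\nabla\Delta P_sJ}{m}+\cO(s\gamma).
\end{equation*}
Thus \eqref{eq:fine} reduces to
\begin{equation}\label{eq:prod}
|s^k\nabla^kP_s(\sqrt\rho f)|\lesssim m(\beta+s\gamma),\qquad k\geq1,\quad f\in\{\nabla\sqrt\rho,\Lambda\}.
\end{equation}
Fix $x$ and let $c=P_s\sqrt\rho(x)$, so that $c\lesssim m^{1/2}$. If $p$ is the kernel of $P_1$, then $|\nabla^kp|\lesssim(p\kappa)^{1/2}$. The Cauchy-Schwarz inequality and the Gaussian Poincar\'e inequality yield, at the point $x$,
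\begin{equation*}
|s^k\nabla^kP_s((\sqrt\rho-c)f)|\lesssim\big(s^2P_s|\nabla\sqrt\rho|^2\big)^{1/2}\big(\kappa_s\ast|f|^2\big)^{1/2}\lesssim sm\gamma.
\end{equation*}
On the other hand $P_s=P_{s/\sqrt2}P_{s/\sqrt2}$, so $|s^k\nabla^kP_sf|^2\lesssim\kappa_s\ast b_s=m\beta^2$. Therefore $c|s^k\nabla^kP_sf|\lesssim m\beta$, and \eqref{eq:prod} follows.
\end{proof}

For $0<r\leq\frac14$ we set
\begin{equation}\label{eq:Gr}
G_r=|v|^2+\int_0^1\beta_s^2\,\frac{ds}{s}+\frac1{|\log r|}\int_0^1\frac{\gamma_s}{\max(s,r)}\,ds.
\end{equation}
Notice that $|\log r|G_r$ increases as $r$ decreases.

\begin{lemma}\label{lemma:conv}
We have $v_s\to v$ in $L^1(\rho)$ as $s\to0$. The functions $G_r$ belong to $L^1(\rho)$ and converge in $L^1(\rho)$ as $r\to0$.
\end{lemma}
\begin{proof}
Let $T_sf=(\kappa_s\ast f)/m_s$. By Lemma \ref{lemma:slow}, $\|T_sf\|_{L^1(\rho)}\lesssim\|f\|_{L^1}$. In particular $\gamma_s$ is bounded in $L^1(\rho)$, and by \eqref{eq:rough} $v_s$ is bounded in $L^2(\rho)$. Since $v_s\to v$ a.e. outside the vacuum and $\rho\,dxdt$ is a finite measure, $v_s\to v$ in $L^1(\rho)$.

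The first term in \eqref{eq:Gr} has $L^1(\rho)$ norm $\|\Lambda\|_{L^2}^2$. By Plancherel's theorem, the norm of the second one is bounded by a multiple of
\begin{equation*}
\int_0^\infty\|b_s\|_{L^1}\frac{ds}s=\|\nabla\sqrt\rho\|_{L^2}^2+\|\Lambda\|_{L^2}^2.
\end{equation*}
The measures $ds/(|\log r|\max(s,r))$ on $(0,1)$ have mass $1+1/|\log r|$ and concentrate at the origin as $r\to0$. It is therefore enough to show that $\gamma_s=T_s\mathcal E$ converges in $L^1(\rho)$ as $s\to0$.

Let $\mathcal E_L=\min(\mathcal E,L\rho)$. Since $\kappa^2$ is a multiple of $\phi\kappa'$, we have
\begin{equation*}
(T_s\mathcal E_L)^2\leq L^2\frac{(\kappa_s\ast\rho)^2}{m_s^2}\lesssim L^2\frac{\kappa'_s\ast\rho}{m_s}.
\end{equation*}
By Lemma \ref{lemma:slow}, $T_s\mathcal E_L$ is bounded in $L^2(\rho)$. It converges a.e. outside the vacuum, hence also in $L^1(\rho)$. Finally, $\mathcal E$ vanishes a.e. on the vacuum, so $\mathcal E_L\to\mathcal E$ in $L^1$ as $L\to\infty$. Consequently $T_s\mathcal E_L\to T_s\mathcal E$ in $L^1(\rho)$, uniformly in $s$.
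\end{proof}

The next Lemma is the main step. It bounds from below the cost of doubling the distance between two trajectories.

\begin{lemma}\label{lemma:double}
There exists $c_0=c_0(d)>0$ with the following property. Let $X,Y$ be integral curves on $I=[t_1,t_2]$, $|I|\leq1$, and let $z=X-Y$. Assume that $v_{\delta_j}(t,X_t)\to\dot X_t$ and $v_{\delta_j}(t,Y_t)\to\dot Y_t$ in $L^1(I)$ for some sequence $\delta_j\to0$. If $0<r\leq\frac14$ and
\begin{equation*}
\sup_I|z|\leq r,\qquad|z(t_2)-z(t_1)|\geq\frac r2,
\end{equation*}
then
\begin{equation*}
|\log r|\int_I\big(G_r(t,X_t)+G_r(t,Y_t)\big)\,dt\geq c_0.
\end{equation*}
\end{lemma}
\begin{proof}
Let
\begin{equation*}
g(t)=|\log r|\big(G_r(t,X_t)+G_r(t,Y_t)\big),\qquad\eps=\int_Ig\,dt,\qquad R=|I|^{1/2}.
\end{equation*}
We may assume $\eps\leq1$. In this proof $\gamma_s$ stands for $\gamma_s(t,X_t)+\gamma_s(t,Y_t)$, and similarly for $\beta_s$. We also set $\nu=|\dot X|+|\dot Y|$. By \eqref{eq:Gr},
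\begin{equation}\label{eq:g}
\frac1r\int_0^r(\gamma_s+\nu^2)\,ds+\int_r^1(\gamma_s+\nu^2)\frac{ds}s+|\log r|\int_0^1\beta_s^2\frac{ds}s\lesssim g.
\end{equation}
As $\gamma_s$ is comparable to $\gamma_{s'}$ for $s/2\leq s'\leq s$, we also have $\gamma_s\lesssim g$ for every $s\in[r,1]$. Moreover $r/2\leq\int_I\nu\lesssim R\eps^{1/2}$, which gives the result if $R\leq r$. From now on $R>r$.

\emph{Step 1: the scales $s<r$.} Let $\xi_X(t)=\int_0^rw_s(t,X_t)\,ds$. For $0<\delta<r$ the definition of $K_s$ gives
\begin{equation*}
\frac d{dt}\int_\delta^rw_s(t,X_t)\,ds=(v_r-v_\delta)(t,X_t)+\int_\delta^r(\dot X\cdot\nabla w_s-K_s)(t,X_t)\,ds.
\end{equation*}
By \eqref{eq:rough} the last integrand is $\lesssim\gamma_s+\nu^2$, and $|w_s|\lesssim1$. We may thus let $\delta=\delta_j\to0$. It follows that $\xi_X$ is absolutely continuous and, by \eqref{eq:g},
\begin{equation}\label{eq:step1}
\Big|\frac d{dt}(X+\xi_X)-v_r(t,X_t)\Big|\lesssim rg.
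\end{equation}
From \eqref{eq:rough}, \eqref{eq:g} and \eqref{eq:step1} we infer
\begin{equation}\label{eq:xi}
|\xi_X|\lesssim\int_0^rs\gamma_s^{1/2}ds\lesssim r^2g^{1/2},\qquad|\dot\xi_X|\lesssim g^{1/2}+rg.
\end{equation}
Lemma \ref{lemma:sup} with $s=r$ then yields $\sup_I|\xi_X|\lesssim r\eps^{1/2}$. The same estimates hold for $Y$. Hence $z_r:=z+\xi_X-\xi_Y$ satisfies
\begin{equation}\label{eq:zr}
\sup_I|z_r-z|\lesssim r\eps^{1/2}.
\end{equation}

\emph{Step 2: the scales $r\leq s\leq R$.} We introduce the averaged Jacobian matrices
\begin{equation*}
M_s(t)=\int_0^1\nabla v_s(t,Y_t+\theta z(t))\,d\theta,\qquad W_s(t)=\int_0^1\nabla w_s(t,Y_t+\theta z(t))\,d\theta,
\end{equation*}
so that $M_sz=v_s(t,X_t)-v_s(t,Y_t)$. The points $Y_t+\theta z(t)$ lie within distance $r\leq s$ of $X_t$. By Lemma \ref{lemma:fields} and slow variation we obtain
\begin{equation}\label{eq:MW}
s|M_s|+|W_s|\lesssim\gamma_s^{1/2},\qquad|\d_sM_s-\dot W_s|\lesssim\frac{\gamma_s+\nu^2}s,
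\end{equation}
where the dot denotes the total time derivative. Indeed $\d_sM_s-\dot W_s$ is the average in $\theta$ of $\nabla K_s-((\dot Y+\theta\dot z)\cdot\nabla)\nabla w_s$. In the same way \eqref{eq:fine} gives
\begin{equation*}
s^{-2}|W_s|+|\dot W_s|\lesssim\frac{\beta_s}{s^2}+\frac{\gamma_s+\nu^2}s.
\end{equation*}
We apply Lemma \ref{lemma:sup}, then the Cauchy-Schwarz inequality in $s$ and \eqref{eq:g}. This gives
\begin{equation}\label{eq:Wsmall}
\int_r^R\sup_I|W_s|\,ds\lesssim\int_r^R\Big(\|\beta_s\|_{L^2(I)}+\|\gamma_s+\nu^2\|_{L^1(I)}\Big)\frac{ds}s\lesssim\eps^{1/2}.
\end{equation}
For each $t\in I$ let $z_s(t)$, $s\in[r,R]$, be the solution to the linear equation
\begin{equation*}
\d_sz_s=W_sz_s,
\end{equation*}
whose value at $s=r$ was defined in Step 1. By \eqref{eq:zr} and \eqref{eq:Wsmall},
\begin{equation}\label{eq:zs}
\sup_I|z_s-z|\lesssim r\eps^{1/2},\qquad\sup_I|z_s|\lesssim r.
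\end{equation}

\emph{Step 3: the evolution of $z_R$.} Since $W\in W^{1,1}(I;C([r,R]))$, the function $z_s$ is absolutely continuous in time, and its equation can be differentiated for a.e. $t$. The defect $E_s=\dot z_s-M_sz_s$ then solves
\begin{equation*}
\d_sE_s=W_sE_s+\big(W_sM_s-M_sW_s+\dot W_s-\d_sM_s\big)z_s.
\end{equation*}
By \eqref{eq:MW} and \eqref{eq:zs}, the source term is $\lesssim r(\gamma_s+\nu^2)/s$. At $s=r$, \eqref{eq:step1} and \eqref{eq:xi} give
\begin{equation*}
|E_r|\lesssim rg+|M_r||\xi_X-\xi_Y|\lesssim rg.
\end{equation*}
Gronwall's inequality in $s$, together with \eqref{eq:Wsmall} and \eqref{eq:g}, shows that $|E_R|\lesssim rg$. Recalling that $|I|=R^2$, we find
\begin{equation*}
|z_R(t_2)-z_R(t_1)|\leq\int_I\big(|M_R||z_R|+|E_R|\big)\,dt\lesssim r\int_I\big(R^{-1}g^{1/2}+g\big)\,dt\lesssim r\eps^{1/2}.
\end{equation*}
In view of \eqref{eq:zs} we conclude that $r/2\leq|z(t_2)-z(t_1)|\lesssim r\eps^{1/2}$.
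\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniq}]
Let $G_0\geq0$ be a finite Borel representative of the limit of $G_r$. By Lemma \ref{lemma:conv} we can choose integers $N_j\to\infty$ and scales $\delta_j\to0$ such that
\begin{equation*}
G:=G_0+\sum_j|G_{r_j}-G_0|+\sum_j|v_{\delta_j}-v|\in L^1(\rho),\qquad r_j:=4^{-N_j}.
\end{equation*}
Then $G_{r_j}\leq G$ for every $j$. Moreover the integral curves along which $G$ is integrable satisfy the convergence assumption of Lemma \ref{lemma:double}.

Let $X,Y$ be as in the statement and $z=X-Y$. Suppose that $z(t)\neq0$ for some $t>t_0$, the case $t<t_0$ being symmetric. For large $k$ let $\tau_k$ be the first time after $t_0$ at which $|z|=2^{-k}$. The sequence $\tau_k$ is decreasing, hence convergent. For large $k$, Lemma \ref{lemma:double} applies on $[\tau_{k+1},\tau_k]$ with $r=2^{-k}$. If $k<2N_j$ we have $|\log r|G_r\leq|\log r_j|G$. Summing over $N_j\leq k<2N_j$ we obtain
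\begin{equation*}
c_0N_j\leq N_j\log4\int_{\tau_{2N_j}}^{\tau_{N_j}}\big(G(t,X_t)+G(t,Y_t)\big)\,dt.
\end{equation*}
The integral tends to zero as $j\to\infty$, which is a contradiction.
\end{proof}

\section{Global existence and stability}\label{sect:glob}
\begin{proof}[Proof of Theorem \ref{th:1}]
For each integer $L\geq1$ we choose nonnegative $\chi,\chi_\ast\in C^\infty_c(\R^d)$ with disjoint supports, such that $\chi=1$ on $B(0,L)$ and $\chi_\ast\not\equiv0$. The pair $(\chi\sqrt\rho+\chi_\ast,\chi\Lambda)$ has density $\chi^2\rho+\chi_\ast^2$ and current $\chi^2J$. It satisfies the assumptions of Section \ref{sect:uniq}, with
\begin{equation*}
Q=\nabla\chi^2\cdot J,\qquad\Omega=\chi^2\,\nabla\wedge J+\nabla\chi^2\wedge J.
\end{equation*}
On $B(0,L)$ its density and velocity are $\rho$ and $v$. Let $G^L$ be the function given by Proposition \ref{prop:uniq}. Let $\mathcal G\subset\mathcal C$ be the Borel set of integral curves $X$ of $v$ such that
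\begin{equation*}
\int_0^TG^L(t,X_t)\,dt<\infty\qquad\textrm{for every integer }L>\sup_t|X_t|.
\end{equation*}
By Proposition \ref{prop:uniq}, each $e_t$ is injective on $\mathcal G$. By the Lusin-Souslin theorem, $e_0(\mathcal G)$ is a Borel set and the inverse $\X:e_0(\mathcal G)\to\mathcal G$ is a Borel map. For the remaining $x$ we let $\X(x)$ be the constant curve.

Let now $\eta$ be as in the statement. For every $L$,
\begin{equation*}
\int_{\{\sup|X|<L\}}\int_0^TG^L(t,X_t)\,dt\,d\eta\leq C\int_0^T\int_{B(0,L)}G^L\rho\,dxdt<\infty.
\end{equation*}
Hence $\eta$ is concentrated on $\mathcal G$, and $X=\X(X_0)$ for $\eta$-a.e. $X$.

By (H3) and Lemma \ref{lemma:super} there exists such a measure with $(e_t)_\#\eta=\rho(t)$. It must equal $\X_\#\rho_0$. Thus $e_0(\mathcal G)$ has full $\rho_0$-measure and $\X$ is a flow. If $\X'$ is another flow, the choice $\eta=\X'_\#\rho_0$ shows that $\X'=\X$, $\rho_0$-a.e.
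\end{proof}

Stability follows from uniqueness by the usual compactness argument, see \cite{AC}.

\begin{proposition}[Continuous dependence]\label{prop:stab}
Let $(\rho^k,J^k)$ and $(\rho,J)$ satisfy (H1)--(H3), with flows $\X^k$ and $\X$. Assume that $\rho^k(t)\to\rho(t)$ in $L^1(\R^d)$ for every $t$, that $J^k\to J$ in $L^1([0,T]\times\R^d)$, and that $\Lambda^k$ is bounded in $L^2([0,T]\times\R^d)$. Then
\begin{equation*}
\int\min\big(1,\|\X^k(x)-\X(x)\|_{\mathcal C}\big)\rho_0(x)\,dx\to0.
\end{equation*}
\end{proposition}
\begin{proof}
The measures $\eta^k=\X^k_\#\rho^k_0$ are tight, because $\rho_0^k$ converges in $L^1$ and $\int\|\dot X\|_{L^2}^2d\eta^k=\|\Lambda^k\|_{L^2}^2$. Any limit point $\eta$ has marginals $\rho(t)$. For a vector field $b$ let
\begin{equation*}
F_b(X)=\min\Big(1,\sup_t\Big|X_t-X_0-\int_0^tb(\tau,X_\tau)\,d\tau\Big|\Big).
\end{equation*}
If $b\in C_c([0,T]\times\R^d)$, then $F_b$ is continuous and $\int F_b\,d\eta^k\leq\|J^k-\rho^kb\|_{L^1}$. Passing to the limit we get $\int F_v\,d\eta\leq2\|v-b\|_{L^1(\rho)}$, and the right hand side can be made arbitrarily small. So $\eta$ is concentrated on integral curves. By Theorem \ref{th:1}, the whole sequence $\eta^k$ converges to $\X_\#\rho_0$.

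Given $\eps>0$, we choose a continuous map $\mathbf Y:\R^d\to\mathcal C$ with $\int\min(1,\|\X-\mathbf Y\|_{\mathcal C})\rho_0<\eps$. Testing $\eta^k$ against $\min(1,\|X-\mathbf Y(X_0)\|_{\mathcal C})$, we find $\int\min(1,\|\X^k-\mathbf Y\|_{\mathcal C})\rho^k_0<\eps$ for large $k$. Since $\rho_0^k\to\rho_0$ in $L^1$, the claim follows.
\end{proof}

\section{Bohmian mechanics and Quantum Magnetohydrodynamics}\label{sect:appl}
It suffices to construct the flows on $[0,T]$ for arbitrary $T$. By uniqueness they agree for different values of $T$, and negative times are treated in the same way.

\begin{proof}[Proof of Theorem \ref{th:2}]
We have $\psi\in C(\R;\mathcal Q)\cap C^1(\R;\mathcal Q^\ast)$, and $\mathcal Q$ embeds continuously in $H^1(\R^d)$. Hence $J\in C(\R;L^1)$, and Lemma \ref{lemma:polar} gives (H1) and (H2). Multiplication by a real $\zeta\in C^\infty_c(\R^d)$ is bounded on $\mathcal Q$. If $q$ is the form of $H$, then, $V$ being Hermitian,
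\begin{equation}\label{eq:cont}
\frac d{dt}\int\zeta\rho\,dx=2\IM q(\zeta\psi,\psi)=\int\nabla\zeta\cdot J\,dx.
\end{equation}
This is (H3), so Theorem \ref{th:1} applies. If $\psi^k_0\to\psi_0$ in $\mathcal Q$, then $\psi^k\to\psi$ in $C([0,T];H^1)$, and we can use Proposition \ref{prop:stab}.
\end{proof}

For Theorem \ref{th:3} we need the local smoothing effect of the Coulomb Hamiltonian. Estimates of this kind are classical, and we include a proof of the version we use.

\begin{lemma}\label{lemma:smooth}
Let $V$ satisfy \eqref{eq:coul}, let $\omega=\langle x\rangle^{-1}$ and $0\leq\sigma\leq\frac12$. Then $\psi=e^{-itH}\psi_0$ satisfies
\begin{equation*}
\|\omega\psi\|_{L^2(0,T;H^{1+\sigma})}+\|\omega\d_t\psi\|_{L^2(0,T;H^{\sigma-1})}\leq C_T\|\psi_0\|_{H^{1/2+\sigma}}.
\end{equation*}
\end{lemma}
\begin{proof}
By Hardy's inequality, duality and interpolation, $V$ maps $H^a$ to $H^{a-1}$ for $0\leq a\leq1$. Thus $H$ has domain $H^2$. For a large constant $c$, the operator $L=H+c$ is an isomorphism from $H^2$ to $L^2$ and from $L^2$ to $H^{-2}$. Moreover
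\begin{equation}\label{eq:conj}
\omega L=\Big(-\frac12\Delta+\mathcal R\Big)\omega,\qquad\mathcal R:H^a\to H^{a-1}\textrm{ bounded for }0\leq a\leq1.
\end{equation}
By density we may assume $\psi_0\in H^2$. We apply the first estimate of Lemma \ref{lemma:KY} in the three variables orthogonal to $S_\alpha$, the free evolution in the other variables being unitary. For $T\leq1$, Duhamel's formula gives
\begin{equation*}
\|U\psi\|_{L^2_tL^2_x}\lesssim\|\psi_0\|_{L^2}+\|V\psi\|_{L^1_tL^2_x}\lesssim\|\psi_0\|_{L^2}+T^{1/2}\|U\psi\|_{L^2_tL^2_x}.
\end{equation*}
Hence $\|V\psi\|_{L^1_tL^2_x}\lesssim\|\psi_0\|_{L^2}$ for small $T$, and by iteration for every $T$. The commutator of $\omega$ and $(1-\Delta)^{1/4}$ is bounded on $L^2$. Therefore the second estimate of Lemma \ref{lemma:KY} and Duhamel's formula yield the case $a=0$ of
\begin{equation}\label{eq:half}
\|\omega e^{-itH}f\|_{L^2(0,T;H^{a+1/2})}\lesssim\|f\|_{H^a},\qquad-2\leq a\leq0.
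\end{equation}
The case $a=-2$ follows by applying this to $L^{-1}f$ and using \eqref{eq:conj}. The other cases follow by interpolation. Taking $f=L\psi_0$ and $a=\sigma-\frac32$ we get
\begin{equation*}
\|\omega L\psi\|_{L^2_tH^{\sigma-1}_x}\lesssim\|\psi_0\|_{H^{1/2+\sigma}}.
\end{equation*}
This gives the bound on $\d_t\psi$. Finally, \eqref{eq:conj} implies $\|\omega\psi\|_{H^{1+\sigma}}\lesssim\|\omega L\psi\|_{H^{\sigma-1}}+\|\omega\psi\|_{H^\sigma}$, and the last term is controlled by \eqref{eq:half} with $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}, (i) and (iii)]
Let $\psi_0\in H^{1/2}$. Lemmas \ref{lemma:smooth} and \ref{lemma:polar} give (H1) and (H2), as well as $\omega|J|\leq|\psi||\omega\nabla\psi|\in L^1([0,T]\times\R^d)$. The continuity equation follows from \eqref{eq:cont} by approximating $\psi_0$ in $H^{1/2}$ and using Lemma \ref{lemma:smooth} again. Hence Theorem \ref{th:1} applies. By Hardy's inequality,
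\begin{equation*}
\int_0^T\int\frac{\omega^2|J|}{\dist(x,S_\alpha)}\,dxdt\lesssim\|\omega\nabla\psi\|_{L^2_tL^2_x}\|\omega\psi\|_{L^2_tH^1_x}<\infty.
\end{equation*}
Thus $|\dot X_t|/\dist(X_t,S_\alpha)$ is integrable along almost every trajectory. Almost every trajectory starts outside $S_\alpha$, so $\log\dist(X_t,S_\alpha)$ remains bounded on $[0,T]$. This proves (i).

For (iii) it is enough to consider $n=1$. If $f\in L^2$, then $e^{it\Delta/2}f\in L^2_{loc}(\R;H^{1/2}_{loc})$ by Lemma \ref{lemma:KY}. Its current $J[f]$ is therefore a distribution which depends continuously on $f$. Let $E=(0,1)\times B(0,1)$, and suppose that $J[f]\in L^1(E)$ for all $f\in H^a$. Let $f_0=e^{-|x|^2/2}$. By the closed graph theorem, the real linear map
\begin{equation*}
f\mapsto J[f_0+f]-J[f_0]-J[f]
\end{equation*}
is bounded from $H^a$ to $L^1(E)$. We write $x=(x_1,x')$ and test this map on
\begin{equation*}
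f_\lambda=e^{i\lambda x_1}e^{-x_1^2/(2\lambda^2)}e^{-|x'|^2/2},\qquad\|f_\lambda\|_{H^a}\lesssim\lambda^{a+1/2},\qquad\lambda\to\infty.
\end{equation*}
We have $e^{it\Delta/2}f_\lambda=e^{i\lambda x_1-i\lambda^2t/2}h_\lambda$, where
\begin{equation*}
h_\lambda=(1+it\lambda^{-2})^{-\frac12}(1+it)^{-\frac{d-1}2}\exp\Big(-\frac{(x_1-\lambda t)^2}{2(\lambda^2+it)}-\frac{|x'|^2}{2(1+it)}\Big).
\end{equation*}
On $\overline E$ the gradients $\nabla h_\lambda$ are bounded, and $h_\lambda$ converges uniformly to a function without zeros. The first component of the image of $f_\lambda$ is
\begin{equation*}
\lambda\RE\big(\overline{e^{it\Delta/2}f_0}\;h_\lambda\,e^{i\lambda x_1-i\lambda^2t/2}\big)+O(1),
\end{equation*}
and its $L^1(E)$ norm is at least a positive multiple of $\lambda$. This forces $a\geq\frac12$.
\end{proof}

We now turn to quantum fluids. Theorem \ref{th:1} makes no use of the balance of momentum. It thus applies to every solution $(\sqrt\rho,\Lambda)\in L^\infty(0,T;H^1\times L^2)$ of the continuity equation which satisfies the generalized irrotationality condition $\nabla\wedge J=2\nabla\sqrt\rho\wedge\Lambda$. This includes the finite energy weak solutions of quantum hydrodynamics constructed in \cite{AM}.

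In the presence of a self-generated magnetic field, the fluid is described by the nonlinear Maxwell-Schr\"odinger system in $\R^3$,
\begin{equation}\label{eq:ms}
\left\{\begin{aligned}
&i\d_tu=-\frac12(\nabla-iA)^2u+\big((-\Delta)^{-1}|u|^2\big)u+|u|^{2(p-1)}u,\\
&\Box A=\mathbb PJ,\qquad\diver A=0,
\end{aligned}\right.
\end{equation}
where $\mathbb P$ is the Leray projection and $1<p<3$. Global finite energy weak solutions were obtained in \cite{ADM}, and in \cite{GNS} without the power term.

\begin{proposition}\label{prop:QMHD}
Let $u,A\in L^\infty(0,T;H^1(\R^3))$ solve \eqref{eq:ms} in the sense of distributions. Then $\rho=|u|^2$ and $J=\IM(\bar u(\nabla-iA)u)$ have a unique flow $\X$. Moreover, if $f$ is a narrowly continuous solution to $\d_tf+\diver(fv)=0$ with $|f|\leq C\rho$, then $f(t)=(\X_t)_\#f(0)$.
\end{proposition}
\begin{proof}
By the Sobolev embedding, $\rho(|A|^2+|\nabla\wedge A|)$ and $J$ belong to $L^\infty_tL^1_x$, and $\d_tu\in L^\infty_tH^{-1}_x$. In particular $u\in C([0,T];L^2)$. Testing the first equation with $\zeta u$, as in \eqref{eq:cont}, we get (H3) and the conservation of mass. Lemma \ref{lemma:polar} gives (H1) and (H2). For the last claim we apply Lemma \ref{lemma:super} to $f+C\rho$, and then the second item of Theorem \ref{th:1}.
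\end{proof}

\section{Appendix - Trajectories avoid the nodes}
Here we prove Theorem \ref{th:3} (ii). Let $\psi_0\in H^{1/2+\sigma}$, $0<\sigma\leq\frac12$. We fix $L\geq1$ and a cutoff $\chi\in C^\infty_c$ equal to one on $B(0,2L)$, and we set $u=\chi\psi$. Let $\eta$ be the restriction of $\X_\#\rho_0$ to the curves contained in $B(0,L)$. By Lemma \ref{lemma:smooth},
\begin{equation*}
u\in C_tL^2_x\cap L^2_tH^{1+\sigma}_x,\quad\d_tu\in L^2_tH^{\sigma-1}_x,\quad(e_t)_\#\eta\leq|u(t)|^2,\quad\int\|\dot X\|_{L^2}^2\,d\eta<\infty.
\end{equation*}
As $s\to0$, $P_s(\psi-u)\to0$ uniformly on $[0,T]\times B(0,L)$. It is then enough to prove the claim for $P_su$ and $\eta$-a.e. $X$. We write $f(t)=u(t,X_t)$. By the bound on the marginals, $\eta$-a.e. curve spends zero time in any given null set of space-time, and it satisfies $f\neq0$ a.e. In this Appendix the constants may depend on $u$, $T$ and $\eta$.

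\begin{lemma}\label{lemma:bdd}
For $\eta$-a.e. $X$ we have $f\in L^\infty(0,T)$.
\end{lemma}
\begin{proof}
By interpolation and the Sobolev embedding, $\nabla u\in L^{2+\theta}_{t,x}$ for some $\theta\in(0,2]$. Let $0<s\leq1$. Cutting the Fourier transform at $|\xi|=1/s$ we write
\begin{equation*}
\d_tu=s^{-1}f_0+\diver f_1,\qquad\|f_0\|_{L^2_{t,x}}+\|f_1\|_{L^2_{t,x}}\lesssim s^\sigma.
\end{equation*}
We define the slowly varying functions
\begin{equation*}
n_s=1+\phi_s\ast|u|^2,\qquad Z^2=\kappa_s\ast|\nabla u|^2,\qquad F^2=\kappa_s\ast(|f_0|^2+|f_1|^2).
\end{equation*}
For $s/2\leq s'\leq s$, the Cauchy-Schwarz inequality gives
\begin{equation*}
|\d_{s'}n_{s'}|+|\nabla n_{s'}|\lesssim n_s^{1/2}Z,\qquad|\d_tn_{s'}|\lesssim s^{-1}n_s^{1/2}F+ZF.
\end{equation*}
Hence $q_s=\log(n_{s/2}/n_s)$ satisfies $|q_s|\lesssim\min(1,sZn_s^{-1/2})$ and
\begin{equation*}
q_s^2\lesssim\frac{s^2Z^2}{n_s},\qquad|q_s\d_tq_s|\lesssim\frac{ZF}{n_s},\qquad|q_s\nabla q_s|^2\lesssim\frac{s^\theta Z^{2+\theta}}{n_s}.
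\end{equation*}
Along a curve we have
\begin{equation*}
\sup_tq_s^2\leq\int_0^T\big(T^{-1}q_s^2+2|q_s\d_tq_s|+2|q_s\nabla q_s||\dot X|\big)\,dt.
\end{equation*}
We integrate with respect to $\eta$, and use the Cauchy-Schwarz inequality for the last term. By Lemma \ref{lemma:slow},
\begin{equation*}
\int\sup_tq_s(t,X_t)^2\,d\eta\lesssim s^2+s^\sigma+s^{\theta/2}.
\end{equation*}
Therefore $\sum_k\sup_t|q_{2^{-k}}(t,X_t)|<\infty$ for $\eta$-a.e. $X$. Since $n_1$ is bounded and $n_s\to1+|u|^2$ a.e., the Lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3} (ii)]
Let $u_s=P_su$. There exists $\mathcal M\in L^2_{t,x}$ such that, for a.e. $t$, all $x$ and $0<s\leq1$,
\begin{equation}\label{eq:max}
|\nabla u_s|\leq\mathcal M,\qquad s|\d_tu_s|+s|\Delta u_s|+s^2|\nabla\Delta u_s|+s^3|\d_t\Delta u_s|\leq s^\sigma\mathcal M.
\end{equation}
To see this we write $\d_tu=g_0+|\nabla|^{1-\sigma}g_1$, with $g_0,g_1\in L^2_{t,x}$. The multipliers $\xi^\alpha|\xi|^{1-\sigma}e^{-|\xi|^2/2}$ have kernels which are $O(\langle y\rangle^{-d-1+\sigma})$. Hence we can take for $\mathcal M$ a multiple of the sum of the maximal functions of $\nabla u$, $|\nabla|^{1+\sigma}u$, $g_0$ and $g_1$.

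Let $g(t)=\mathcal M(t,X_t)$. Since
\begin{equation*}
\int\int_0^T\frac{g^2}{|f|^2}\,dt\,d\eta\leq\|\mathcal M\|_{L^2_{t,x}}^2,
\end{equation*}
for $\eta$-a.e. $X$ we have $g/|f|\in L^2(0,T)$, and so $g\in L^2(0,T)$ by Lemma \ref{lemma:bdd}. We fix such a curve, with $\dot X\in L^2$, and allow the constants to depend on it. Let $I\subset[0,T]$ be an interval with $|I|\leq1$. For $s^2\leq|I|$, Lemma \ref{lemma:sup} and \eqref{eq:max}, applied to $\d_su_s=s\Delta u_s$ along the curve, give
\begin{equation*}
\sup_{t\in I}|\d_su_s(t,X_t)|\lesssim s^{\sigma-1}\|g\|_{L^2(I)}.
\end{equation*}
This is integrable in $s$. Thus $u_s(t,X_t)$ converges uniformly to a continuous representative of $f$. For $s=|I|^{1/2}$ we obtain, using \eqref{eq:max} once more,
\begin{equation*}
\sup_{t\in I}|f(t)-u_s(t,X_t)|+\int_I\Big|\frac d{dt}u_s(t,X_t)\Big|\,dt\lesssim\|g\|_{L^2(I)}.
\end{equation*}
Consequently
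\begin{equation*}
\sup_{t,t'\in I}|f(t)-f(t')|\lesssim\big\|g/|f|\big\|_{L^2(I)}\sup_I|f|.
\end{equation*}
Suppose that $f(t_0)=0$. On a sufficiently short interval $I$ containing $t_0$ we would get $\sup_I|f|\leq\frac12\sup_I|f|$, that is $f=0$ on $I$. This is impossible, because $f\neq0$ a.e.
\end{proof}

\end{document}
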